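\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}

\title{General Elephants on Canonical $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective $3$-fold with canonical singularities and $-K_X$ ample over a base $Z$. If $Z$ is a point, assume $h^0(-K_X)\ge2$. This paper proves that the general elephant of $X$ is Du Val if and only if two explicit conditions on the singular locus hold, one at points and one along curves. Each condition can fail, and both are empty when $X$ is terminal. The main tool is a Riemann--Roch function that cannot increase under a flip.
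\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An \emph{elephant} of a $3$-fold is an anticanonical divisor. Reid's general elephant conjecture \cite{ypg} predicts that, when $-K_X$ is relatively ample, the general elephant should have only Du Val singularities. Many explicit classifications start from this property. For example, Ducat \cite{duc} assumes it in his study of divisorial extractions from singular curves. It is known for Gorenstein canonical Fano $3$-folds and for several kinds of terminal contraction (see \S\ref{known}).

This paper decides the question for arbitrary canonical singularities, over an arbitrary base and with no restriction on the Picard number. Canonical $3$-folds include the anticanonical models of weak Fano $3$-folds and the Fano $3$-folds considered in the Graded Ring Database \cite{bkr}. The conjecture is false in this generality, but there turn out to be exactly two obstructions.

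A \emph{crepant centre} of $X$ is the centre of an exceptional divisor of discrepancy $0$. For an irreducible curve $\Gamma\subset X$ with normalisation $\nu\colon\widetilde\Gamma\to X$, put
\[ d(\Gamma)=\deg\big(\nu^*\sO_X(-K_X)/\text{torsion}\big)\in\ZZ. \]
A \emph{general elephant over $Z$} is a general member of $|H-K_X|$, where $H$ is the pullback of a sufficiently ample divisor on $Z$.

\begin{thm}\label{main}
Let $f\colon X\to Z$ be a contraction of a complex projective $3$-fold with canonical singularities, with $-K_X$ ample over $Z$. Consider the conditions
\begin{enumerate}
\item[(a)] no non-Gorenstein point of $X$ is a crepant centre,
\item[(b)] $d(\Gamma)\ge0$ for every curve $\Gamma\subset\Sing X$ contracted by $f$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item Suppose that $\dim Z>0$, or that $Z$ is a point and $h^0(-K_X)\ge2$. Then the general elephant over $Z$ is Du Val if and only if \textup{(a)} and \textup{(b)} hold.
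\item Suppose that $Z$ is a point, $h^0(-K_X)=1$, and \textup{(a)} and \textup{(b)} hold. Then the unique elephant is reduced and irreducible.
\end{enumerate}
\end{thm}

Condition (a) is the exact local obstruction (Corollary \ref{local}). Condition (b) is global. In \S\ref{egb} there is a Fano $3$-fold with $h^0(-K_X)=6$ that has Du Val elephants near each point, while all its global elephants are non-normal. In part (2) the elephant need not be Du Val, even if $X$ is terminal.

A terminal $3$-fold has no crepant centres. So the theorem gives Reid's conjecture for every $K$-negative contraction of a projective terminal $3$-fold to a base of positive dimension, including del Pezzo fibrations with multiple fibres.

The proof studies the function $N\mapsto\chi(N)-\chi(N+K_X)$. This is the Riemann--Roch function of an elephant, but it is defined whether or not a good elephant exists. In \S2 it is shown to satisfy the same basic inequality as on a Du Val surface. In \S3 it is shown not to increase under flips. These two facts let us rule out fixed components in \S4, much as Saint-Donat \cite{sd} does on a K3 surface. In \S5 a bad singularity of the general elephant is turned into a fixed component on another model. That last step follows the idea of the Sarkisov program, as in Alexeev \cite{al} and Corti \cite{co}.

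\section{Preliminaries}

We work over $\CC$. A divisor is an integral Weil divisor unless stated otherwise, and its birational transforms are denoted by the same letter. Write $\chi(N)$ for $\chi(\sO(N))$. If $N$ is $\QQ$-Cartier on a klt variety then $\sO(N)$ is Cohen--Macaulay \cite[5.25]{km98}. Hence $\chi(N)=-\chi(K-N)$ on a projective klt $3$-fold. \emph{Vanishing} means the relative Kawamata--Viehweg theorem for such divisors.

\subsection{Du Val singularities}

\begin{lem}\label{surf}
Let $D$ be a divisor on a projective surface $T$ with Du Val singularities. Then
\[ \chi(D)=\chi(\sO_T)+\tfrac12D(D-K_T)-\sum_{p\in\Sing T}B_p(D), \]
where $B_p(D)$ depends only on the local class of $D$ at $p$. Moreover $B_p(0)=0$ and $B_p(D+D')\le B_p(D)+B_p(D')$.
\end{lem}

\begin{proof}
Let $\pi$ be the minimal resolution. Any divisor $\widetilde D$ with $\pi_*\widetilde D=D$ satisfies $\chi(\widetilde D)\le\chi(D)$, with equality when $\sO(\widetilde D)=\pi^*\sO(D)/\text{torsion}$. Over each $p$, the vector $v=\widetilde D-\pi^*D$ runs through a coset of the root lattice in the weight lattice. So the formula holds with $B_p(D)=\min(-\frac12v^2)$, taken over this coset.

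The Weyl group preserves each coset. We may therefore choose a minimising vector $v$ for $D$ that is $\pi$-nef, and a minimising vector $v'$ for $D'$ with $-v'$ $\pi$-nef. Then $v'$ is effective, so $vv'\ge0$ and $-(v+v')^2\le-v^2-v'^2$.
\end{proof}

\subsection{Canonical $3$-fold singularities}\label{can}

Outside a finite set, a canonical $3$-fold $X$ is locally the product of a disc with a smooth or Du Val surface \cite{ypg}. So there are finitely many non-Gorenstein points, and every curve in $\Sing X$ is a crepant centre. A \emph{terminalisation} is a projective crepant birational morphism $Y\to X$ with $Y$ terminal and $\QQ$-factorial. Its exceptional divisors are exactly the crepant divisors of $X$. The general elephant of a terminal singularity is Du Val \cite[(6.4)]{ypg}.

Let $S\ge0$ be a divisor with $K_X+S$ Cartier. Then $S$ is Cartier outside a finite set, and all discrepancies of $(X,S)$ are integers. By inversion of adjunction \cite[5.50, 5.51]{km98},
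\begin{equation}\label{adj}
S\text{ is Du Val}\iff(X,S)\text{ is canonical}.
\end{equation}
In that case $S$ contains no crepant centre, and its pullback to any crepant model is again Du Val.

\subsection{Flips and flops}\label{flips}

Let $g\colon(C\subset U)\to(o\in W)$ be a small contraction of an analytic terminal $3$-fold germ, with $C=g^{-1}(o)$ irreducible and $K_U\cdot C\le0$. We use three known results.
\begin{enumerate}
\item[(F1)] The flip or flop $U^+$ exists and is terminal. Sequences of flips terminate, as do sequences of $N$-flops for a fixed $\QQ$-Cartier divisor $N$ \cite{mo,kol,kaw}.
\item[(F2)] There is a Du Val member $T\in|{-K_U}|$. For flips this is \cite[Theorem 1.7]{km92}. For flops, pull back a general elephant of the terminal singularity $o\in W$.
\item[(F3)] Let $\sU$ be a flat deformation of $U$ over a disc. Then $g$ extends to a contraction $\sU\to\sW$. Its flip or flop $\sU^+\to\sW$ exists and has central fibre $U^+$ \cite[(11.4), (11.7), (11.10)]{km92}. As usual, a relatively anti-ample $\QQ$-Cartier divisor on $\sU$ becomes $\QQ$-Cartier and relatively ample on $\sU^+$.
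\end{enumerate}

\subsection{The general elephant conjecture}\label{known}

\subsubsection*{Known results}
Shokurov \cite{sh} proved the conjecture for smooth Fano $3$-folds, and Reid \cite{re} for Gorenstein canonical ones. For terminal Fano $3$-folds there are partial results of Alexeev \cite{al} and Takagi \cite{ta}, and counterexamples with $h^0(-K_X)\le1$ (see Sano \cite{sa}). Koll\'ar--Mori \cite{km92} and Mori--Prokhorov \cite{mp09} treat terminal contractions whose fibre is an irreducible curve. Many reducible fibres are covered in \cite{mp24}. Kawakita \cite{kk03,kk05} treats terminal divisorial contractions to points, also by means of singular Riemann--Roch.

\subsubsection*{Notation}
From now on $f\colon X\to Z$ is as in Theorem \ref{main}. On every model over $Z$ we write $f$ for the map to $Z$, and put
\[ A=H-K. \]
If $Z$ is a point then $H=0$. Otherwise we take $H$ so large that $A$ is ample on $X$, the sheaf $f_*\sO_X(A)$ is globally generated, and $d(\Gamma)+H\Gamma\ge0$ for all curves $\Gamma\subset\Sing X$ not contracted by $f$.

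A section of $\sO_X(A)$ with divisor $S$ is a rational section of $\sO(A)$ on every model. Its order along a prime divisor $v$ over $X$ is $v(S)-a(v,X)$, where $a$ denotes discrepancy. Call $v$ \emph{fixed} if this order is positive for general $S$. This does not depend on $H$. A divisor is \emph{vertical} if it maps to a finite subset of $Z$. So when $Z$ is a point every divisor is vertical.

\subsection{Running the minimal model program}

Let $Y\to X$ be a terminalisation. Then $Y$ and its small modifications over $Z$ are of Fano type over $Z$. In particular their relative cones of curves are polyhedral.

\begin{lem}\label{mmp}
Let $N$ be a divisor on $Y$ with $N-K_Y$ big over $Z$. There is a sequence $Y\dashrightarrow Y'$ of terminal flops and $K$-negative flips over $Z$, after which one of the following holds.
\begin{enumerate}
\item $N-K$ is nef over $Z$.
\item There is a divisorial extremal contraction over $Z$ on which $N$ and $N-K$ are both negative. Either it is $K$-negative, or it contracts a crepant divisor of $X$.
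\end{enumerate}
\end{lem}

\begin{proof}
First run the $N$-MMP over $X$, stopping if a divisor is about to be contracted. The steps are flops. If $N$ becomes nef over $X$, then $sN-K$ is nef over $Z$ for small $s>0$. Let $s\le1$ be maximal with this property.

If $s<1$, there is an extremal ray $R$ with $(sN-K)R=0$ and $NR<0$. Then $KR<0$ and $(N-K)R<0$. The contraction of $R$ is birational because $sN-K$ is big. If it is divisorial we stop. Otherwise we flip, which keeps $sN-K$ nef, and repeat. The process ends by termination of flips.
\end{proof}

\section{Riemann--Roch for a Virtual Elephant}

Let $V$ be a projective $\QQ$-factorial canonical $3$-fold over $Z$. For a divisor $N$ put
\[ \psi_V(N)=\chi(N)-\chi(N-A)=\chi(N)+\chi(H-N). \]
Note that $\psi(N)=\psi(H-N)$, and that $\psi(0)$ is the same on all models.

\begin{defn}
Call $V$ \emph{admissible} if
\begin{enumerate}
\item the general member of $|L-K_V|$ is Du Val for every sufficiently ample Cartier divisor $L$, and
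\item $d(\Gamma)+H\Gamma\ge0$ for every curve $\Gamma\subset\Sing V$.
\end{enumerate}
\end{defn}

If $V$ is terminal then it is admissible, by \S\ref{can}.

\begin{prop}\label{rr}
Suppose that $V$ is admissible.
\begin{enumerate}
\item For all divisors $D$ and $G$ on $V$,
\[ \psi_V(D+G)\ge\psi_V(D)+\psi_V(G)-\psi_V(0)+A\cdot D\cdot G. \]
\item If $\pi\colon Y\to V$ is a terminalisation and $N$ is any divisor on $Y$, then $\psi_V(\pi_*N)\ge\psi_Y(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $L$ sufficiently ample, and general members $T\in|A+L|$ and $T'\in|L|$. Both are Du Val. For a divisor $N$ on $V$, the quotient $\sO(N)/\sO(N-T)$ is Cohen--Macaulay, so it is the reflexive sheaf $\sO_T(N|_T)$. The same holds for $T'$. Hence
\begin{equation}\label{two}
\psi_V(N)=\chi(T,N|_T)-\chi(T',(N-A)|_{T'}).
\end{equation}

The surface $T'$ misses the non-Gorenstein points. It meets $\Sing V$ only in $L\Gamma$ general points of each singular curve $\Gamma$, and does so transversally. The sections of $\sO(A+L)$ generate a line bundle of degree $d(\Gamma)+(H+L)\Gamma$ on $\widetilde\Gamma$. So $T$ meets $\Gamma$ transversally in that many general points, and possibly also at non-Gorenstein points. By admissibility, \emph{each singular point of $T'$ can be matched with a different point of $T$ on the same curve $\Gamma$}. Near matched points $V$ is a product and $A$ is Cartier. Therefore the two surface germs are isomorphic, compatibly with the restrictions of our divisors.

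(1) Apply Lemma \ref{surf} to \eqref{two}. The terms $B_p$ at matched points cancel, leaving
\[ \psi_V(N)=q(N)-\sum_{p\in T\text{ unmatched}}B_p(N|_T). \]
Here $q$ is a quadratic polynomial with leading part $\frac12(T-T')N^2=\frac12AN^2$. Now use the subadditivity of $B_p$.

(2) Formula \eqref{two} also holds on $Y$, with the Du Val surfaces $\pi^*T$ and $\pi^*T'$. These map birationally to $T$ and $T'$. Let $\sF=\sO_{\pi^*T}(N)$. Then $\pi_*\sF$ has finite colength in $\sO_T(\pi_*N)$. For $p\in T$, let $\delta_p\ge0$ be the colength at $p$ plus the length of $(R^1\pi_*\sF)_p$. Define $\delta_p$ for $p\in T'$ in the same way. Then
\[ \psi_V(\pi_*N)-\psi_Y(N)=\sum_{p\in T}\delta_p-\sum_{p\in T'}\delta_p. \]
Over a general point of $\Gamma$, the map $\pi$ is the product of a disc with the minimal resolution. So matched points have the same $\delta_p$, and the difference is nonnegative.
\end{proof}

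\section{Behaviour under Flips and Flops}

\subsection{An irreducible curve}

Let $g\colon(C\subset U)\to(o\in W)$ be as in \S\ref{flips}. Write $\ell(N)$ for the length of $R^1g_*\sO_U(N)$.

\begin{lem}\label{key}
If $N$ is a $\QQ$-Cartier divisor with $NC<0$, then $\ell(N)\le\ell(N+K_U)$.
\end{lem}

The lemma is immediate when $C$ does not lie on the elephant. We reduce to that situation by changing a patching map, as in Mori \cite[\S1b]{mo}, so that $C$ acquires a nonzero period.

\begin{proof}
If $(N-K)C\ge0$ then $\ell(N)=0$ by vanishing. So assume $(N-K)C<0$. Take $T$ as in (F2). If $C\not\subset T$ then $T$ is finite over $W$. In that case $R^1g_*\sO(N-T)\to R^1g_*\sO(N)$ is onto, and we are done. So assume $C\subset T$.

\smallskip\noindent\emph{Step 1: a deformation.}
Since $K_T\sim0$, there is a $2$-form $\omega$ generating $\omega_T$. At a general point of $C$ choose a coordinate polydisc $U_1=\{|u|<3,\ |v|,|w|<\varepsilon\}$ in which
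\[ T=\{w=0\},\qquad C=\{v=w=0\},\qquad\omega=du\wedge dv, \]
and trivialise $\sO(N)$ on it. Shrink $U$ around $C$ and let $U_0$ be the complement of $\{|u|\le1\}$. Let $\Delta$ be a small disc with coordinate $t$. Glue $U_0\times\Delta$ to $U_1\times\Delta$ over $1<|u|<3$ by
\[ (u,v,w,t)\longmapsto(u,v',w,t),\qquad v'=v+t/u. \]
As a germ along $C$, this gives a deformation $\sU\to\Delta$ of $U$. The divisor $T$ and the sheaf $\sO(N)$ glue to give $\sT$ and $\sO(\sN)$. All of these data are locally products with $\Delta$. Let $G\colon\sU\to\sW$ be the contraction given by (F3). We shrink $\sW$ freely.

\smallskip\noindent\emph{Step 2: $T_t$ contains no compact curve if $t\ne0$.}
A small neighbourhood of the compact curves on the minimal resolution of $T$ retracts onto them, and $\omega$ restricts to zero on each. So $\omega=d\lambda$ there, for a $C^\infty$ form $\lambda$.

Suppose that $B\subset T_t$ is an irreducible compact curve. Put $B_1=B\cap\{|u|\le2\}$ and $\gamma=\partial B_1$, perturbing the radius if necessary. The chart $U_0$ contains no compact curve, so $B_1\neq\emptyset$. Hence $u$ maps $B_1$ properly onto the disc, with some degree $n\ge1$. Since $v'$ is holomorphic on $B_1$, we have $\int_\gamma v'\,du=0$. Therefore
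\[ \int_\gamma v\,du=-2\pi i\,nt\ne0. \]
On the other hand, $B\setminus B_1$ lies in $U_0$, so it is a piece of holomorphic curve in the original surface $T$. The form $\omega$ vanishes on it, so $\int_\gamma\lambda=0$ by Stokes' theorem. On the bidisc $T\cap U_1$ the form $\lambda+v\,du$ is closed, hence exact. So $\int_\gamma v\,du=0$, which is a contradiction.

\smallskip\noindent\emph{Step 3: specialisation.}
Put $\sF=R^1G_*\sO(\sN)$ and $\sF'=R^1G_*\sO(\sN-\sT)$. Both are finite over $\Delta$. Since $R^2G_*=0$, the quotients $\sF/t\sF$ and $\sF'/t\sF'$ have lengths $\ell(N)$ and $\ell(N+K)$. By Step 2, the map $\sF'\to\sF$ is onto over $t\ne0$. Thus
\[ \operatorname{rank}_\Delta\sF\le\operatorname{rank}_\Delta\sF'\le\ell(N+K). \]
It remains to show that $\sF$ has no $t$-torsion. Equivalently, we must show that $G_*\sO_{\sU}(\sN)\to g_*\sO_U(N)$ is onto.

All the contractions involved are small, so this can be checked on $\sU^+$. The $4$-fold $\sU^+$ is terminal, being a flip or flop of $\sU$, and $\sN$ is $\QQ$-Cartier on it. So $\sO_{\sU^+}(\sN)$ is Cohen--Macaulay and restricts to $\sO_{U^+}(N)$. On $U^+$ the divisor $N-K$ is relatively ample, so $R^1\sO_{U^+}(N)=0$. By Nakayama's lemma $R^1\sO_{\sU^+}(\sN)=0$, which gives the required surjectivity.
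\end{proof}

\subsection{The general case}

\begin{prop}\label{mono}
Let $Y\to W\leftarrow Y^+$ be an extremal flop or $K$-negative flip of projective $\QQ$-factorial terminal $3$-folds over $Z$. Then $\psi_Y(N)\ge\psi_{Y^+}(N)$ for every divisor $N$.
\end{prop}

\begin{proof}
Replacing $N$ by $H-N$ if necessary, we may assume that $-N$ is nef on $Y$ over $W$. Let $\ell$ and $\ell^+$ be the lengths of the first direct images on $W$ from the two sides. The divisor $H$ is locally trivial over $W$, and $\ell^+(N+K)=0$ by vanishing. So the Leray spectral sequence gives
\begin{equation}\label{diff}
\psi_Y(N)-\psi_{Y^+}(N)=\ell(N+K)-\ell(N)+\ell^+(N).
\end{equation}
If $N$ is numerically trivial over $W$ then $\ell(N)=0$ and we are done.

Otherwise we factor the map in the analytic category, as in \cite[\S8]{kaw}. While there is an irreducible curve contracted over $W$ on which $N$ is negative, contract this curve alone and flip or flop it. In the case of a flip, $N$ is locally over $W$ a positive rational multiple of $K$, so every step is $K$-negative. In the case of a flop every step is a flop. Formula \eqref{diff} holds for each step, as an identity on compact complex spaces. By Lemma \ref{key}, no step increases $\psi(N)$.

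By (F1) we reach a model $Y_n$ on which $N$ is nef over $W$. Since $N$ is ample on $Y^+$ over $W$, the map $Y_n\dashrightarrow Y^+$ is a small morphism. Both $N$ and $K$ are pulled back from $Y^+$. So $\psi_{Y_n}(N)=\psi_{Y^+}(N)$ by vanishing.
\end{proof}

\section{Fixed Components}

Let $Y\to X$ be a terminalisation. For a prime divisor $G\subset Y$, put $e(G)=\dim|G|$ if $Z$ is a point, and $e(G)=0$ otherwise.

\subsection{Prime divisors}

The next lemma is the analogue of the inequality $C^2\ge-2$ for an irreducible curve on a K3 surface.

\begin{lem}\label{prime}
Let $G\subset Y$ be a vertical prime divisor that is not exceptional over $X$. If $Z$ is a point, assume that $A-G$ is linearly equivalent to a nonzero effective divisor. Then
\[ \psi_Y(G)-\psi_Y(0)\ge e(G)-1. \]
\end{lem}

\begin{proof}
Apply Lemma \ref{mmp} with $N=G$. By Proposition \ref{mono} it is enough to prove the inequality on $Y'$. Since $H$ is trivial on $G$,
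\[ \psi_{Y'}(G)-\psi_{Y'}(0)=\big(\chi(G)-\chi(\sO_{Y'})\big)-\chi(\sO_G). \]
We have $R^if_*\sO_{Y'}=0$ for $i>0$, so $H^2(\sO_G)$ embeds in $R^3f_*\sO(-G)$. If $\dim Z>0$ this sheaf is zero for dimension reasons. If $Z$ is a point it is dual to $H^0(G-A)=0$. Hence $\chi(\sO_G)\le1$, and it remains to prove that $\chi(G)-\chi(\sO_{Y'})\ge e(G)$.

In case (1) of Lemma \ref{mmp}, vanishing gives $R^if_*\sO(G)=0$ for $i>0$. So $\chi(G)-\chi(\sO_{Y'})$ is the length of $f_*\sO(G)/\sO_Z$, which is at least $e(G)$.

In case (2) the contraction $h\colon Y'\to Y''$ is $G$-negative, so it contracts $G$, and $e(G)=0$. As $G$ is not crepant, $h$ is $K$-negative and $Y''$ is terminal. Vanishing gives $R^ih_*\sO(K-G)=0$ for $i>0$. The subsheaf $h_*\sO(K-G)\subset\omega_{Y''}$ has finite colength, because the discrepancy of $G$ is at least $1$ when $h(G)$ is a curve. Therefore
\[ \chi(G)=-\chi(K-G)\ge-\chi(\omega_{Y''})=\chi(\sO_{Y'}). \qedhere \]
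\end{proof}

\begin{lem}\label{vert}
Every fixed component of $|A|$ on $Y$ is vertical.
\end{lem}

\begin{proof}
We may assume $\dim Z>0$. Let $S\subset Y$ be the pullback of a general hyperplane section of $Z$. It is smooth, and $-K_S$ is nef and big over $f(S)$. So $S$ is a union of weak del Pezzo surfaces, or else $S\to f(S)$ has fibres of dimension at most $1$ and $R^1f_*\sO_S=0$. In both cases $-K_S$ has no fixed curve, locally over $f(S)$. Its sections extend to $Y$, since $R^1f_*\sO(-K_Y-S)=0$. So a fixed component cannot meet $S$.
\end{proof}

\subsection{Adding one component at a time}

\begin{prop}\label{fixed}
Suppose that $|A|\ne\emptyset$ and that one of the following holds:
\begin{enumerate}
\item[(i)] no crepant divisor of $X$ is fixed;
\item[(ii)] $Y\to X$ factors through an admissible small $\QQ$-factorialisation $V\to X$.
\end{enumerate}
If $\dim Z>0$, then $|A|$ has no fixed component on $Y$. If $Z$ is a point, then the general member of $|A|$ on $Y$ is a prime divisor.
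\end{prop}

\begin{proof}
In case (i) put $V=Y$. In both cases $V$ is admissible, and no component $G$ of a general member of $|A|$ on $V$ is exceptional over $X$. So $A^2G>0$ for each such component.

Split this general member as $D+D'$, with both parts effective and nonzero. Put $x=A^2D>0$ and $y=A^2D'>0$. The Hodge index theorem gives $AD^2\le x^2/(x+y)$, so
\[ A\cdot D\cdot D'=x-AD^2\ge\frac{xy}{x+y}>0. \]
Hence some component $G$ of $D'$ has $A\cdot D\cdot G>0$. Suppose that Lemma \ref{prime} applies to the transform of $G$ on $Y$. Then both parts of Proposition \ref{rr} give $\psi_V(D+G)>\psi_V(D)+e(G)-1$. As $\psi_V$ takes integer values,
\begin{equation}\label{step}
\psi_V(D+G)\ge\psi_V(D)+e(G).
\end{equation}

\smallskip\noindent\emph{The case where $Z$ is a point.}
Here $\psi(0)=2$, and $\psi_V(A)=\dim|A|$ by vanishing. Suppose that the general member on $Y$ is not prime. Let $G_1,\dots,G_n$ be its components that are not exceptional over $X$, repeated according to multiplicity. Lemma \ref{prime} applies to each of them. Start from $\psi_V(G_1)\ge1+e(G_1)$ and use \eqref{step} repeatedly. This gives
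\[ \dim|A|\ge1+\sum_i\dim|G_i|. \]
But $\sum_i\dim|G_i|\ge\dim|A|$ by Bertini's theorem. Indeed, the general member of the mobile part is zero, or is prime, or is a sum of at least $\dim|A|$ members of a pencil. The pencil is rational because $H^1(\sO_Y)=0$. This is a contradiction.

\smallskip\noindent\emph{The case $\dim Z>0$.}
Write $|A|=|M|+F$ on $Y$, where $F$ is the fixed part, and suppose that $F\ne0$. By Lemma \ref{vert}, $F$ is vertical. So $M\ne0$ and $M$ is big over $Z$. On $V$, start from $M$ and add the components of $F$ using \eqref{step}. Together with Proposition \ref{rr}(2), this gives
\[ \psi_V(A)\ge\psi_V(M)\ge\psi_Y(M). \]

Now apply Lemma \ref{mmp} with $N=-F$. Case (2) cannot occur, because $|M|$ has no fixed component. So $M$ is nef and big over $Z$ on $Y'$, which is of Fano type. By vanishing, the sheaves $\sO(M)$, $\sO(-F)=\sO(K+M-H)$ and $\sO_{Y'}$ have no higher direct images on $Z$. It follows that $\chi(\sO_F)=h^0(\sO_F)>0$ on $Y'$. It also follows that $\chi(Y',M)=\chi(V,A)$, since both sheaves have direct image $f_*\sO_X(A)$ and no higher direct images. By Proposition \ref{mono},
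\[ \psi_Y(M)\ge\psi_{Y'}(M)=\chi(Y',M)-\chi(Y',-F)=\psi_V(A)+\chi(\sO_F)>\psi_V(A). \]
This is a contradiction.
\end{proof}

\section{Singularities of the General Elephant}

\subsection{Extracting a bad divisor}

\begin{prop}\label{duval}
Suppose that $\dim Z>0$ or $h^0(-K_X)\ge2$. If no crepant divisor of $X$ is fixed, then the general member $S\in|A|$ is Du Val.
\end{prop}

\begin{proof}
By Proposition \ref{fixed}(i), $|A|$ has no fixed component on $X$. Suppose that $(X,S)$ is not canonical. Take a log resolution on which the mobile part of $|A|$ is free. Let $c$ be the minimum of $a(v,X)/v(S)$ over its exceptional divisors $v$ with $v(S)>0$, and let $\Sigma$ be the finite set of those attaining the minimum. Then $c<1$. Also $c>0$, because no crepant divisor is fixed.

Put $\Theta=cS+(1-c)B$, where $B\sim_\QQ A$ is a general $\QQ$-divisor with small coefficients. The pair $(X,\Theta)$ is klt and canonical, and $K_X+\Theta\sim_\QQ H$. Its exceptional divisors of discrepancy $0$ are the members of $\Sigma$ and the crepant divisors of $X$.

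\smallskip\noindent\emph{Step 1: a model for each $E\in\Sigma$.}
By \cite[1.4.3]{bchm} there is a $\QQ$-factorial model $h\colon Y_E\to X$ whose only exceptional divisor is $E$. On $Y_E$ we have
\begin{equation}\label{mob}
H-K_{Y_E}\sim_\QQ\Theta\sim_\QQ cS+(1-c)h^*A.
\end{equation}
Apply \cite[1.2]{bchm} to the klt pair $(Y_E,(1+\varepsilon)\Theta)$. This shows that $-K_{Y_E}$ has a birational ample model
\[ X_E=\Proj_Z\sR_E,\qquad\sR_E=\bigoplus_{m\ge0}f_*\sO_{Y_E}(-mK_{Y_E}). \]
Here $\sR_E$ is the subalgebra of $\sR=\bigoplus f_*\sO_X(-mK_X)$ consisting of the sections that are regular along $E$.

Since $S$ moves and $A$ is ample on $X$, formula \eqref{mob} shows that $Y_E\dashrightarrow X_E$ contracts no divisor other than possibly $E$. Suppose that it contracts $E$. Then $X_E$ and $X$ are isomorphic in codimension $1$, so $\sR_E$ and $\sR$ agree in sufficiently divisible degrees. But a general section of $\sR$ of such a degree has a pole along $E$, as $a(E,X)>0$. So $Y_E\dashrightarrow X_E$ is small.

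\smallskip\noindent\emph{Step 2: the choice of $E$.}
Choose $E\in\Sigma$ so that $\sR_E$ is maximal under inclusion. Since $K+\Theta$ is pulled back from $Z$, the pairs $(X_E,\Theta)$ and $(X,\Theta)$ have the same discrepancies. So every $v$ that is exceptional over $X_E$ satisfies
\[ a(v,X_E)\ge a(v,X,\Theta)\ge0. \]
Thus $X_E$ is canonical. If $a(v,X_E)=0$, then $v\in\Sigma$ or $v$ is crepant over $X$.

Suppose that $a(v,X_E)=0$ and $v\in\Sigma$. Every section in $\sR_E$ is then regular along $v$, so $\sR_E\subset\sR_v$. By maximality $\sR_E=\sR_v$, and so $X_E=X_v$. This is impossible, since $v$ is a divisor on $X_v$ by Step 1. Therefore every crepant divisor of $X_E$ is a crepant divisor of $X$.

\smallskip\noindent\emph{Step 3: the contradiction.}
Along $E$, a general section of $\sO_X(A)$ has order $(1-c)E(S)>0$, where $E(S)$ is the multiplicity of $S$ along $E$. Hence $f_*\sO_{X_E}(-K)=f_*\sO_X(-K)$, and $E$ is a fixed component on $X_E$. The crepant divisors of $X_E$ are not fixed, and $-K_{X_E}$ is ample over $Z$. This contradicts Proposition \ref{fixed}(i) for $X_E$, after enlarging $H$ if necessary. So $(X,S)$ is canonical, and $S$ is Du Val by \eqref{adj}.
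\end{proof}

\begin{cor}\label{local}
Let $X$ be a projective canonical $3$-fold satisfying \textup{(a)}, and let $L$ be a sufficiently ample Cartier divisor. Then the general member of $|L-K_X|$ is Du Val.
\end{cor}

\begin{proof}
Take $Z=X$ in Proposition \ref{duval}. The base locus of $|L-K_X|$ is the finite set of non-Gorenstein points. By (a) it contains no crepant centre.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose first that the general elephant is Du Val. By \S\ref{can} it contains no crepant centre. Every elephant passes through every non-Gorenstein point, so (a) holds. Every elephant contains each $f$-contracted curve with $d(\Gamma)<0$, so (b) holds.

Conversely, assume (a) and (b), and let $V\to X$ be a small $\QQ$-factorialisation. We claim that $V$ is admissible. A crepant centre of $V$ that maps to a point of $X$ lies over a Gorenstein point. So $V$ satisfies (a), and Corollary \ref{local} applies to $V$.

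Now let $\Gamma\subset\Sing V$ be a curve. If it is contracted in $X$, then $K_V$ is trivial near $\Gamma$ and $d(\Gamma)=H\Gamma=0$. Otherwise it maps birationally onto a curve $\Gamma_X\subset\Sing X$. The pullback of $\sO_X(-K_X)$ maps to $\sO_V(-K_V)$, isomorphically at the general point of $\Gamma$, so $d(\Gamma)\ge d(\Gamma_X)$. Then $d(\Gamma)+H\Gamma\ge0$, by (b) or by the choice of $H$. This proves the claim.

Apply Proposition \ref{fixed}(ii) to a terminalisation of $V$. If $Z$ is a point and $h^0(-K_X)=1$, this gives part (2). In the situation of part (1) it shows that no crepant divisor is fixed. Proposition \ref{duval} then shows that the general elephant is Du Val. \qed

\section{Examples and Consequences}

\subsection{An obstruction at a point}

The quotient singularity $\frac19(1,4,7)$ is canonical and not Gorenstein. The weight $\frac19(3,3,3)$ defines a crepant divisor centred at the origin. So (a) fails, and this singularity has no Du Val elephant.

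\subsection{An obstruction along a curve}\label{egb}

Let $Q=(x^2+y^2+z^2=0)\subset\PP^3_{x,y,z,w}$ be the quadric cone. Let $G=(\ZZ/2)^2$ act on $Q$ by even sign changes of $x,y,z$, and on $\PP^1$ as the Klein four-group. Each involution has finitely many fixed points on $Q\times\PP^1$. So $X=(Q\times\PP^1)/G$ is Fano.

Its singular locus consists of points $\frac12(1,1,1)$ and the image $\Gamma\cong\PP^1$ of $\{\text{vertex}\}\times\PP^1$. Along $\Gamma$ the transverse singularity is $A_1$, except at three points of type $\frac14(1,3,2)$. These three points are canonical, and the third coordinate cuts out an $A_3$ elephant at each. So $X$ satisfies (a).

Each nontrivial character of $G$ occurs twice in $H^0(-K_Q)$ and once in $H^0(-K_{\PP^1})$. The trivial character does not occur in the latter. Hence $h^0(-K_X)=6$. The group acts trivially on the fibre of $\omega_Q$ at the vertex. So $\sO_X(-K_X)$ restricts on $\Gamma$, modulo torsion, to the sheaf of vector fields vanishing at the three branch points. Thus $d(\Gamma)=-1$. Every elephant contains $\Gamma$ and is Cartier at its general point, so every elephant is non-normal.

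\subsection{A single elephant}

As in \cite[\S4]{sa}, consider
\[ X=(x^{15}+xy^7+z^5+u^3+v^3=0)\subset\PP(1,2,3,5,5). \]
This is a quasismooth terminal Fano $3$-fold with $h^0(-K_X)=1$. At the point $P_y$ its elephant is $(z^5+u^3+v^3=0)/\frac12(1,1,1)$, which is not Du Val. So the bound $h^0(-K_X)\ge2$ in Theorem \ref{main}(1) is sharp.

\subsection{Fano $3$-folds}

\begin{cor}
Let $X$ be a canonical Fano $3$-fold with $h^0(-K_X)\ge2$ that satisfies \textup{(a)} and \textup{(b)}. Then the general elephant $S$ is a K3 surface with Du Val singularities. If these have total rank $\mu$, then $\rho(X)+\mu\le20$.
\end{cor}

\begin{proof}
We have $K_S\sim0$, and $H^1(\sO_S)=0$ by vanishing. As $S$ is ample, the Hodge index theorem shows that $N^1(X)\to N^1(S)$ is injective. The minimal resolution of $S$ has Picard number at most $20$.
\end{proof}

\subsection{Divisorial extractions from curves}

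The standing hypothesis of \cite{duc} holds whenever a terminal extraction exists.

\begin{cor}
Let $P\in\Gamma\subset X$ be a point on a curve in a smooth algebraic $3$-fold. Suppose that there is a terminal divisorial extraction $\sigma\colon Y\to X$ of $\Gamma$. Then the general hypersurface containing $\Gamma$ is Du Val at $P$.
\end{cor}

\begin{proof}
Shrink $X$ so that, away from $P$, the curve $\Gamma$ is smooth and $\sigma$ is its blowup. Choose a smooth projective compactification in which the closure of $\Gamma$ is smooth away from $P$, and extend $\sigma$ by the blowup. By Theorem \ref{main}, the general elephant $S_Y$ over $X$ is Du Val. We have $\sigma_*\sO(-K_Y)=\mathcal I_\Gamma\otimes\omega_X^{-1}$, so $S=\sigma(S_Y)$ is a general hypersurface containing $\Gamma$. The pair $(X,S)$ is crepant to $(Y,S_Y)$, so it is canonical. Now apply \eqref{adj}.
\end{proof}

\end{document}
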